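\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\e{\varepsilon}
\def\p{\partial}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cG{{\mathcal G}}
\newcommand\cL{{\mathcal L}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Singularity models for Lagrangian mean curvature flow]
{Singularity models and blow-up rates for closed Lagrangian mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification. Primary 53E10, 53C38, 35B44.}

\begin{abstract}
We determine which exact asymptotically conical special Lagrangians in $\C^n$, $n\geq3$, model singularities of Lagrangian mean curvature flow that form at a polynomial rate, and which rates occur. The answer is an arithmetic condition on the expansion of the special Lagrangian at infinity. When it holds, the singularity is realized by a closed flow. No symmetry or nondegeneracy is assumed. The condition holds whenever the ends are planar, and there are examples in every dimension $n\geq4$ for which it fails at all rates.
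\end{abstract}

\maketitle

\section{Introduction}

A Lagrangian mean curvature flow in $\C^n$ is locally the gradient graph of a solution of
\begin{equation}\label{PMA}
\frac{\p u}{\p t}=\sum_{i=1}^n\arctan\lambda_i(D^2u).
\end{equation}
Chau, Chen and Yuan \cite{CCY} proved that an entire graph of slope at most slightly more than $1$ never becomes singular. Their estimates, like those of \cite{CCH,NY}, rest on a blow-up argument: a singularity would produce a non-flat special Lagrangian, and a Bernstein theorem forbids this. Here we study the converse. Given a non-flat special Lagrangian, is there a singularity that produces it, and how fast does that singularity form?

Throughout, $n\geq3$, flows are defined for $t<0$, and $\tau=-t$. Let $\cC=(0,\infty)\times S$ be an immersed special Lagrangian cone whose link $S$ is closed and possibly disconnected. We write $r$ for its radial coordinate and $s=(\tau+r^2)^{1/2}$. Lagrangians near $\cC$ are described as graphs of closed one-forms, see \S2. The notation $f=O_*(m)$ means that $r^j|\nabla^jf|\leq C_jm$ for all $j\geq0$.

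Let $\Sigma$ be a connected, non-flat, properly immersed, exact special Lagrangian which is \emph{asymptotically conical} to $\cC$. That is, outside a compact set it is the graph of $d\phi$, where $\phi=O_*(r^{2-\eta})$ for some $\eta>0$. Exactness determines the potential $\phi$ up to one additive constant common to all ends, see \eqref{G}.

\begin{defn}\label{resonant}
Let $N>1/2$. We call $\Sigma$ \emph{$N$-resonant} if for some $\delta>0$
\begin{equation}\label{res}
\phi=\sum_{j\in\Z,\ 1\leq j\leq 2N}r^{2-j/N}\phi_j+k\log r+\mathrm{const}+O_*(r^{-\delta}),
\end{equation}
where $\phi_j\in C^\infty(S)$, $k\in\R$, and $k=0$ unless $2N\in\Z$.
\end{defn}

\begin{defn}\label{model}
A Lagrangian mean curvature flow $L_t$ in a ball about the origin has a \emph{singularity modelled on $\Sigma$} at a continuous scale $\e(t)\to0$ if the following hold.
\begin{enumerate}
\item[(a)] $\e(t)^{-1}L_t\to\Sigma$ smoothly on compact sets as $t\to0$.
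\item[(b)] For some $R$, the rest of $L_t$ near the origin is the graph of $du(\cdot,t)$ over $\cC\cap\{r\geq R\e\}$, with the ends labelled as for $\Sigma$. Moreover $r^{j-2}|\nabla^ju|\to0$ as $\e/r+s\to0$, for each $j\geq1$.
\item[(c)] $|du|\leq Cs^{1+\eta}$ for some $\eta>0$.
\end{enumerate}
The \emph{order} of the singularity is $\liminf_{t\to0}\log\e(t)/\log\tau$.
\end{defn}

Condition (b) says that there is no further bubble between $\Sigma$ and the tangent flow $\cC$. Condition (c) says that $\cC$ is approached at some polynomial rate. Our main result is the following.

\begin{thm}\label{main}
For $\Sigma$ as above and $1/2<N<\infty$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\Sigma$ is $N$-resonant.
\item[(ii)] There is a mean curvature flow $L_t\subset\C^n$, $-T\leq t<0$, of closed, exact, zero-Maslov immersed Lagrangians with a singularity modelled on $\Sigma$ at the scale $\tau^N$. It converges smoothly away from the origin as $t\to0$, and $\tau^N\sup_{L_t}|A|\to\sup_\Sigma|A|$.
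\item[(iii)] Some Lagrangian mean curvature flow in a ball has a singularity of order $N$ modelled on $\Sigma$.
\end{enumerate}
\end{thm}

Neves \cite{N} showed that tangent flows of zero-Maslov flows are unions of special Lagrangian cones. Joyce \cite[\S3]{J2} proposed special Lagrangians in $\C^n$ as models at the curvature scale, and Li and Sz\'ekelyhidi \cite{LS} obtained such blow-up limits at multiplicity one conical singularities. Finite time singularities with an identified special Lagrangian model have been found under symmetry assumptions \cite{W,MW,LW}, and for Lawlor necks in dimension two \cite{Sz}.

The closest work is that of Stolarski and Su \cite{SS1,SS2}. For cohomogeneity-one necks they construct noncompact, embedded, almost calibrated flows with $\sup|A|\sim\tau^{-K/2}$, for all integers $K\geq2$ when $n\geq4$ and for $K=2,3,4$ when $n=3$. They sketch a compact version, and prove that their Lawlor neck pinches with $K\geq3$ have bounded mean curvature. The quantization of rates by eigenfunctions on a cone goes back to Vel\'azquez \cite{V}. Asymptotically conical self-shrinking hypersurfaces were realized by closed flows in \cite{LZ}.

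Theorem \ref{main} allows an arbitrary cone, arbitrary topology and an unbounded potential. Resonance is automatic for two large classes.

\begin{thm}\label{yes}
\begin{enumerate}
\item[(i)] If every end of $\Sigma$ is asymptotic to a plane, then $\Sigma$ is $N$-resonant for every integer $N\geq1$.
\item[(ii)] If $d\phi=O_*(r^{-1-\delta})$ for some $\delta>0$, then $\Sigma$ is $N$-resonant exactly for $N=1,\frac32,2,\dots$. For each such $N$, the closed flow in Theorem \ref{main} can be chosen to have bounded mean curvature.
\end{enumerate}
\end{thm}

In general, however, resonance is a real obstruction.

\begin{thm}\label{no}
For every $n\geq4$ there is an exact asymptotically conical special Lagrangian in $\C^n$, diffeomorphic to $\R\times\T^{n-1}$, no translate or dilate of which models a singularity of order $N\in(1/2,\infty)$.
\end{thm}

\begin{rem}
The closed flows we construct are immersed and are not almost calibrated. We make no claim about singularities of infinite order, or about those which approach their tangent flow too slowly to satisfy (c).
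\end{rem}

The mechanism is the following. If $\e=\tau^N$, then $\e\Sigma$ has potential $\e^2\phi(\cdot/\e)$, and \eqref{res} says that its non-decaying part is a \emph{polynomial} in $\tau$, up to a function of time alone. A polynomial can be completed to a formal solution of the flow on $\cC$ by solving finitely many equations on the link. The remaining error is so small that its correction is $o(\e^2)$ on the neck. Hence no modulation of $\Sigma$ is needed, and its Jacobi fields play no role. The main difficulty is to invert the linearized operator uniformly as the neck degenerates. We combine a barrier, valid on every minimal submanifold, with a solution operator on the cone. Similar inner weights are treated by blow-up arguments in \cite{STW,SS1,SS2}.

For the converse we expand an arbitrary flow at its singular point, in the manner of pointwise Schauder theory, until the error reaches $\e^2$. Only integer powers of $\tau$ appear before that stage, and comparison with $\Sigma$ gives \eqref{res}. The difficulty is that the formal solution might break down at a scale larger than $\e$, and this has to be excluded.

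In \S2 we collect facts on potentials and on the heat equation on $\cC$. Theorem \ref{main} is proved in \S3, and Theorems \ref{yes} and \ref{no} in \S4.

\section{Preliminaries}

We write $f\lesssim g$ for $f\leq Cg$, and $c$ for a small positive constant that may change from line to line. Let $\omega=\sum dx_i\wedge dy_i$ and $\lambda=\sum(x_idy_i-y_idx_i)$. A family $F_t$ of Lagrangian immersions has \emph{velocity potential} $\mathcal V$ if $d\mathcal V=\omega(dF,\p_tF)$. If the Lagrangian angle $\theta$ is real valued, we call $\mathcal V-\theta$ the \emph{defect}. A family with zero defect is a mean curvature flow up to reparametrization. We normalize $\theta=0$ on $\Sigma$ and $\cC$.

We use the Lagrangian neighborhoods of \cite[\S4, \S7]{J1}, whose construction is the same for immersions. There is a symplectic local diffeomorphism $\Phi$ from $\{|p|<cr\}\subset T^*\cC$ to $\C^n$ which extends the immersion of $\cC$ and commutes with dilations. Consequently
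\[
\Phi^*\lambda=d\langle p,r\p_r\rangle-2p,
\]
where $p$ also denotes the tautological one-form. There is a neighborhood $\Psi$ of $\Sigma$ with $\Psi(x,p)=\Phi(x,d\phi+p)$ for $r\geq R_0$. Since $\Sigma$ is exact,
\begin{equation}\label{G}
\Psi^*\lambda=dG-2p,\qquad G=\langle p,r\p_r\rangle+r\phi_r-2\phi\quad\text{for }r\geq R_0 .
\end{equation}
The second identity is our normalization of $\phi$.

The graph of $du$ over $\cC$ has velocity potential $u_t$ and angle
\[
\Theta[u]=\Delta u+Q(u).
\]
Here $Q(u)$ is a smooth function of the point of $S$ and of $(r^{-1}\nabla u,\nabla^2u)$, and it vanishes to second order at $0$. Now let $W(y,t)$ be a function of $y\in\Sigma$. By \eqref{G}, the family $\e\Psi(y,\e^{-2}d_yW)$, which we call the graph of $dW$ over $\e\Sigma$, has velocity potential
\begin{equation}\label{vel}
\p_tW-\e\e'\,G(y,\e^{-2}d_yW).
\end{equation}
On the ends this family is the graph of $du$ over $\cC$, where $u=\phi_\e+W$ and $\phi_\e=\e^2\phi(\cdot/\e)$. There \eqref{vel} equals $u_t$, computed at a fixed point of $\cC$.

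A \emph{monomial of type $(i,e)$} is a function $\tau^ir^e(\log r)^l\psi$, with integers $i,l\geq0$, $e\in\R$ and $\psi\in C^\infty(S)$. Its \emph{degree} is $2i+e$. A multilinear term of the Taylor series of $Q$, evaluated on monomials of types $(i_a,e_a)$, is $r^{-2}$ times a sum of monomials of type
\begin{equation}\label{type}
(i,e)=\Big(\sum i_a,\ 2+\sum(e_a-2)\Big).
\end{equation}
We call it a \emph{product of type $(i,e)$} and of degree $2i+e$.

\begin{lem}\label{formal}
Let $e\geq0$. There is a linear operator $\cG$ with the following property. If $r^2g$ is a sum of monomials of type $(i,e)$, then $(\p_t-\Delta)\cG g=g$, and $\cG g$ is a sum of monomials of types $(i-l,e+2l)$, $0\leq l\leq i$.
\end{lem}

\begin{proof}
For a polynomial $P$ with coefficients in $C^\infty(S)$, and $\p=d/d\log r$,
\[
\Delta\big(r^eP(\log r)\big)=r^{e-2}\big(\Delta_S+(e+\p)(e+\p+n-2)\big)P.
\]
The operator on the right is triangular and invertible on the orthogonal complement of $\ker(\Delta_S+e(e+n-2))$. On that kernel it is $\p(\p+2e+n-2)$, which is onto on polynomials. Fix a right inverse $\Delta^{-1}$ accordingly, and put $\cG=-\sum_{l\geq0}\Delta^{-l-1}\p_t^l$. The sum is finite.
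\end{proof}

Let $\Gamma$ be the set of $\gamma\geq0$ for which there is a nonzero harmonic function $r^\gamma\psi_\gamma$ on $\cC$, with $\psi_\gamma\in C^\infty(S)$. Put $\cD=\Gamma+2\Z_{\geq0}$. A \emph{heat polynomial} is a finite sum of terms $\tau^ir^{\gamma+2l}\psi_\gamma$ which solves the heat equation. Its degrees lie in the discrete set $\cD$.

\begin{lem}\label{taylor}
Let $0<\beta<n-2$ and $0<\mu\notin\cD$. If $v_t=\Delta v$ and $|v|\leq r^{-\beta}$ on $\{s<1\}$, then there is a unique heat polynomial $P$ with degrees less than $\mu$ such that $|v-P|\leq Cs^\mu$ on $\{s<1/2\}$. The constant $C$ and the coefficients of $P$ are bounded independently of $v$.
\end{lem}

\begin{proof}
On $\{r\leq2/3,\ \tau\leq4/9\}$ the function $\big(r^2+(n-2-\beta)(4/9-\tau)\big)^{-\beta/2}$ is a supersolution. Adding a small multiple of $r^{2-n}$ to handle the vertex, we see that a multiple of it bounds $|v|$. So $v$ is bounded on smaller cylinders.

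Cutting off at $r=\varrho$ costs energy $O(\varrho^{n-2})$, so $v$ is a finite energy solution across the vertex. Energy estimates for difference quotients in time then bound each $v_j=\p_t^jv$ in $H^1$ on smaller cylinders, uniformly in $t$. Hardy's inequality and interior estimates give $v_j=O_*(r^{1-n/2})$.

Recall the standard elliptic expansion on a cone \cite{LM}. If $f=O(r^{m_0})$ and $\Delta f=O_*(r^{m-2})$ near the vertex, with $2-n<m_0<m\notin\Gamma$, then $f=\sum_{\gamma<m}r^\gamma\psi_\gamma+O_*(r^m)$, with corresponding bounds. Apply this repeatedly to $\Delta v_j=v_{j+1}$. Since $\Delta(r^{\gamma+2l+2}\psi_\gamma)$ is a nonzero multiple of $r^{\gamma+2l}\psi_\gamma$, we obtain
\[
v_j=\sum_{\gamma+2l<\mu}r^{\gamma+2l}\,\p_t^j\psi_{\gamma,l}(t)+O(r^\mu)
\]
for all $j$, where $\psi_{\gamma,l}(t)$ lies in the eigenspace of $\gamma$ and has bounded derivatives of all orders. Taylor expansion at $t=0$ gives $P$. By interior estimates, $(\p_t-\Delta)P=O(s^{\mu-2})$ on $\{r\geq s/2\}$, so $P$ is a heat polynomial. Uniqueness is clear.
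\end{proof}

\begin{lem}\label{solve}
Let $\beta,\mu$ be as in Lemma \ref{taylor}. If $f$ is locally H\"older continuous on $\cC\times(-\infty,0)$ and $r^2|f|\leq s^\mu(s/r)^\beta$, then $(\p_t-\Delta)v=f$ has a solution with $|v|\lesssim s^\mu(s/r)^\beta$. The map $f\mapsto v$ is linear, and it is the same for all $\mu$ in one component of $\R\setminus\cD$.
\end{lem}

\begin{proof}
Use a dyadic partition of unity to write $f=\sum_{j\in\Z}f_j$, with $f_j$ supported in $\{2^{j-1}\leq s\leq2^{j+1}\}$. Since $-\Delta r^{-\beta}=\beta(n-2-\beta)r^{-\beta-2}$, exhaustion by annuli gives a solution $v_j$ of $(\p_t-\Delta)v_j=f_j$ which vanishes for large $\tau$ and satisfies $|v_j|\lesssim2^{j(\mu+\beta)}r^{-\beta}$. It is unique by the maximum principle.

Let $P_j$ be its heat polynomial from Lemma \ref{taylor}, applied at the scale $2^{j-1}$. Choose $\mu_-<\mu<\mu_+$ in one component of $\R\setminus\cD$. Then
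\[
|v_j-P_j|\lesssim
\begin{cases}
2^{j\mu}(2^{-j}s)^{\mu_+},&s\leq2^{j-2},\\
2^{j(\mu+\beta)}r^{-\beta}+2^{j\mu}(2^{-j}s)^{\mu_-},&s\geq2^{j-2}.
\end{cases}
\]
Hence $v=\sum_j(v_j-P_j)$ converges and has the required properties.
\end{proof}

\section{Proof of Theorem \ref{main}}

Clearly (ii) implies (iii). We prove the other two implications.

\begin{proof}[Proof that (i) implies (ii)]
Let $\e=\tau^N$ and $J=\lfloor2N\rfloor$. Take the constant in \eqref{res} to be zero, and call the remainder $\phi^\flat$. Decrease $\delta<1$ so that $q:=N(2+\delta)\leq J+1$, and note that $q>1$. Put $\mu_0=2q-\delta$, so that $\mu_0>4N$. Fix
\begin{equation}\label{mu}
\mu\in(4N,\mu_0)\setminus\cD,\qquad 0<\beta<n-2,\qquad \mu+\beta>2N(2+\beta).
\end{equation}
Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We will choose $R_0$ large, then $r_0$ small, then $r_1\ll r_0$, and finally $T\ll r_1^2$. We work on $0<\tau\leq T$.

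\medskip
{\bf Step 1 (closing up the cone).}
Let $\Sigma'$ be a small translate of $\e_1\Sigma$ which misses the origin, with $\e_1$ small and fixed. Over $\{1\leq r\leq3\}$ it is the graph of a small form $d\phi'$, with $\phi'$ normalized as in \eqref{G}. Choose functions $f_\pm$ on this annulus, with small differentials, such that
\[
f_-=0,\quad f_+=\phi'\quad\text{for }r\leq2,\qquad f_\pm=\pm\e_1(3-r)^{3/2}\quad\text{near }r=3 .
\]
The graphs of $df_\pm$ join smoothly along a fold over $r=3$. Together with $\cC\cap\{r\leq1\}$ and the compact part of $\Sigma'$, they form a compact immersed Lagrangian $L^0$ whose only singularity is the vertex of $\cC$.

The primitives $r\p_rf_\pm-2f_\pm$ of $\lambda$ match, so $L^0$ is exact. The fold has the same form on every end. Hence the angle, continued from the value $0$ on $\cC$, reaches the same multiple of $\pi$ on $\Sigma'$ through each end, and so it is real valued on $L^0$. Extend $\Phi|_{\{r\leq1\}}$ to a Lagrangian neighborhood of $L^0$, and extend $r$ by values greater than $1$ to the rest of $L^0$.

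Glue $\e\Sigma\cap\{r\leq1\}$ to $L^0\cap\{r\geq R_0\e\}$ along the common annulus in $\cC$. This gives closed manifolds $M_t$. Regions such as $\{r\leq r_0\}$ are understood to include the compact core of $\e\Sigma$. Let $\zeta=1-\chi(r/R_0\e)$. Let $D_t$ be the time derivative at a fixed point of $\Sigma$ where $\zeta=0$, and at a fixed point of $L^0$ where $\zeta=1$, interpolated by $\zeta$.

On $\{r\leq r_0\}$ put $\rho=(\e^2+|z|^2)^{1/2}$, where $z$ is the position vector of $\e\Sigma$. Extend $\rho$ to the rest of $M_t$ so that it is bounded above and below there, with bounded derivatives. On $M_t$ we set $s=(\tau+\rho^2)^{1/2}$, which is comparable to the earlier $s$ where both are defined. We have $\rho\gtrsim s^{2N}$ and $|D_t\rho|\lesssim\rho/s^2$.

\medskip
{\bf Step 2 (approximate solution).}
Let $U_j=\tau^jr^{2-j/N}\phi_j$ for $1\leq j\leq J$, with $k\tau^{2N}\log r$ added when $j=2N$. With $U=\sum U_j$, \eqref{res} reads
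\[
\phi_\e+k\e^2\log\e=U+\phi^\flat_\e .
\]
We define $V=\sum_{j=1}^JV_j$ inductively. Give $U_j$ and $V_j$ the index $j$, and give a product the sum of the indices of its factors. Let $g_j$ be the sum of those products of index $j$ in the Taylor series of $Q(U+V)$ that have at least one factor from $V$. It involves only indices less than $j$. Set
\[
V_j=\cG(g_j-\p_tU_j).
\]
By \eqref{type} and Lemma \ref{formal}, $V_j$ consists of monomials of types $(j-l,\,2-j/N+2l)$ with $1\leq l\leq j$.

On $\{R_0\e\leq r\leq2r_0\}$ the quantity
\[
\sigma=s^2r^{-1/N}\approx(\e/r)^{1/N}+r^{2-1/N}
\]
is small. Write $\Lambda$ for a fixed power of $|\log r|$, and note that $|\log r|\lesssim|\log s|$ here. Then
\begin{equation}\label{sizes}
\begin{aligned}
r^{-1}dU_j&=O_*(\sigma^j),& r^{-2}V_j&=O_*\big(\sigma^j(r/s)^2\Lambda\big),\\
r^{-2}\phi^\flat_\e&=O_*(\sigma^q),& \p_t\phi^\flat_\e&=O_*\big(\sigma^q(r/s)^2\big).
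\end{aligned}
\end{equation}
In particular $r^{-2}V=O_*(r^{2-1/N}\Lambda)$.

Take the graph of $dW$ over $\e\Sigma$, where $W=k\e^2\log\e+\zeta V$. For $r\geq R_0\e$ it has the potential $\phi_\e+W$ over $\cC$. Multiply this potential by $\chi(r/r_0)$, and extend it by zero over $L^0$. We obtain closed, exact, zero-Maslov Lagrangians parametrized by $M_t$. Let $E_1$ be their defect.

Since $\Theta[\phi_\e]=0$, on $\{2R_0\e\leq r\leq r_0\}$ we have
\[
E_1=\p_t\phi^\flat_\e+\p_t(U+V)-\big(\Theta[\phi_\e+V]-\Theta[\phi_\e]\big).
\]
By \eqref{sizes}, replacing $\phi_\e$ by $U$ in the last bracket changes it by $O_*(\sigma^q(r/s)^2\Lambda)$. After this replacement all terms of index at most $J$ cancel. Every remaining product, and the Taylor remainder, contains a factor from $V$, so together they are $O_*(\sigma^{J+1}(r/s)^2\Lambda)$. On $\{r\leq2R_0\e\}$, \eqref{vel} and \eqref{sizes} give $E_1=O(\e^2\tau^{-1}|\log\tau|^C)$. Thus on $\{r\leq r_0\}$
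\begin{equation}\label{E1}
\rho^2|E_1|\lesssim s^{2q-2}\rho^{2-\delta}|\log s|^C\lesssim s^{\mu_0}|\log s|^C .
\end{equation}

Fix $0<\alpha<\min\{1,2q-2\}$. Let $|f|_\alpha$ and $|f|_{2+\alpha}$ be the scale invariant parabolic H\"older norms on the backward cylinder of radius $c\rho$ at a given point, intersected with $\{\tau\leq T\}$. The functions $U$ and $V$ are polynomial in $\tau$, and $\p_t^j\phi^\flat_\e=O_*(\tau^{q-j}r^{-\delta})$. So \eqref{E1} also holds for $|E_1|_\alpha$. Define
\[
w=s^\mu(s/\rho)^\beta,\qquad \|v\|_X=\sup w^{-1}|v|_{2+\alpha},\qquad \|f\|_Y=\sup\rho^2w^{-1}|f|_\alpha .
\]

Away from the vertex, $E_1$ extends to $t=0$ with a H\"older exponent larger than $\alpha$. Add $\tau(1-\chi(r/r_1))E_1(\cdot,0)$ to the potential over $L^0$. This is our approximate solution, and we call its defect $E$. On $\{r\leq r_1\}$ we have $E=E_1$. On $\{r\geq r_1\}$, the $C^\alpha$ norm of $E-\chi(r/r_1)E_1(\cdot,0)$ tends to zero as $T\to0$ with $r_1$ fixed. By \eqref{E1} and $\mu<\mu_0$,
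\begin{equation}\label{E}
\|E\|_Y\leq Cr_1^c+o(1)\qquad\text{as }T\to0 .
\end{equation}

\medskip
{\bf Step 3 (the linearized operator).}
Adding a function $v$ on $M_t$ to the potentials changes the defect to $E+\cL v+\mathcal N(v)$. Here $\cL=D_t-a^{ij}\nabla_{ij}-b^i\nabla_i$, and $\mathcal N$ vanishes to second order in $(\rho^{-1}\nabla v,\nabla^2v)$. After rescaling by $\rho$, the operator $\cL$ is uniformly parabolic with bounded $C^\alpha$ coefficients. Put $a=N-1/2$. By \eqref{vel} and \eqref{sizes}, the rescaled coefficients of
\begin{align}
\cL-(D_t-\Delta_{\e\Sigma})&\quad\text{are }O(\rho^c)\text{ on }\{r\leq r_0\},\label{L1}\\
\cL-(\p_t-\Delta_\cC)&\quad\text{are }O(s^c)\text{ on }\{s^{1+a}\leq r\leq r_0\},\label{L2}
\end{align}
in $C^\alpha$. All constants are independent of $r_1$ and of $T\leq r_1^2$.

\smallskip
{\bf Claim.} For small $T$, the operator $\cL:X\to Y$ has a right inverse whose norm is bounded independently of $r_1$ and $T$.
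\smallskip

Since $\e\Sigma$ is minimal,
\[
-\Delta_{\e\Sigma}\,\rho^{-\beta}=\beta\rho^{-\beta-2}\Big(n-(\beta+2)\frac{|z^\top|^2}{\rho^2}\Big)\geq\beta(n-2-\beta)\rho^{-\beta-2}.
\]
When we apply $D_t-\Delta_{\e\Sigma}$ to $w$, the time derivative and the derivatives of $s^{\mu+\beta}$ contribute $O(s^{-2}w)$. On $\{r\geq r_0\}$ all the weights are comparable to $1$. So by \eqref{L1}, if $r_0$ is small and $K$ is large, then
\[
(\cL+Ks^{-2})w\geq c\rho^{-2}w\qquad\text{on }M_t .
\]

Let $\|f\|_Y\leq1$. Solve $(\cL+Ks^{-2})v_1=f$ with $v_1=0$ at $\tau=T$. The maximum principle and the Schauder estimates give $\|v_1\|_X\lesssim1$. Where $s^2\geq2T$ we have $\rho\approx s$, and integration in time gives $|v_1|\lesssim Ts^{-2}w$. Choose $\kappa\in(0,1)$ with $[\mu-\kappa,\mu]\cap\cD=\emptyset$, and put $m=\min\{1,(\sqrt T/s)^\kappa\}$. By interpolation, $f_1=Ks^{-2}v_1$ satisfies
\[
\rho^2|f_1|_\alpha\lesssim(\rho/s)^2\,mw\lesssim m\,s^\mu .
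\]

Let $\chi_1$ be a cutoff function with bounded scale invariant derivatives, supported in $\{s^{1+a}\leq r\leq r_0\}$ and equal to $1$ on $\{2s^{1+a}\leq r\leq r_0/2\}$. Regard $\chi_1f_1$ as a function on $\cC$, constant in time for $\tau\geq T$. Apply Lemma \ref{solve} with $\beta/2$ in place of $\beta$, for both exponents $\mu$ and $\mu-\kappa$. With the Schauder estimates, this gives a solution of $(\p_t-\Delta_\cC)v_2=\chi_1f_1$ satisfying
\[
|v_2|_{2+\alpha}\lesssim(r/s)^{\beta/2}\,mw .
\]
Now
\[
\cL(v_1+\chi_1v_2)-f=(\chi_1^2-1)f_1+[\cL,\chi_1]v_2+\chi_1(\cL-\p_t+\Delta_\cC)v_2 .
\]
The first two terms on the right are supported in two regions. In the inner one $\rho\lesssim s^{1+a}$ and $s^2\lesssim T$, so $\rho/s\lesssim T^c$. In the outer one $r\geq r_0/2$, so $m\lesssim T^c$. By \eqref{L2}, the third term carries the factor $s^cm\lesssim T^{c'}$. Thus the right side has $Y$ norm $O(T^c)$. Since $f\mapsto v_1+\chi_1v_2$ is linear and bounded, a Neumann series proves the Claim.

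\medskip
{\bf Step 4 (the exact solution).}
By \eqref{mu} and $\rho\gtrsim s^{2N}$,
\begin{equation}\label{small}
\rho^{-2}w\lesssim s^{\mu+\beta-2N(2+\beta)}\lesssim s^c .
\end{equation}
Hence $\|\mathcal N(v)-\mathcal N(v')\|_Y\lesssim(\|v\|_X+\|v'\|_X)\|v-v'\|_X$ on a small ball in $X$. By \eqref{E}, the Claim and the contraction principle, there is a small $v\in X$ for which the defect vanishes.

This gives a closed, exact, zero-Maslov flow $L_t$. Parabolic regularity gives bounds on all derivatives at the scale $\rho$. In particular $|A|\lesssim1/\rho$, and the flow converges smoothly away from the origin. By \eqref{sizes} and \eqref{small}, near the origin $L_t$ is a graph over $\e\Sigma$ of scale invariant size $O(s^c)$. The remaining sheets avoid a ball about the origin. Conditions (a), (b), (c) follow, and so does $\tau^N\sup|A|\to\sup_\Sigma|A|$.
\end{proof}

\begin{proof}[Proof that (iii) implies (i)]
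We work where $s$ is small. There the angle has a small real valued branch $\theta$. Adding a function of time on each end, we may assume $u_t=\Theta[u]$. By (b), (c) and interpolation, $\Theta[u]=O(s^c)$ along $r=\sqrt\tau$. Subtracting a constant on each end and using (c), we obtain
\begin{equation}\label{start}
|u|\lesssim s^{\mu_1}\qquad\text{for some }\mu_1\in(2,3).
\end{equation}

\smallskip
{\bf Claim 1.} There are constants $c(t)$, the same on all ends, such that $\e^{-2}u(\e\,\cdot,t)-c(t)\to\phi$ locally uniformly for large $r$.
\smallskip

The differentials converge by (a), so we only have to compare different ends. Fix a path in $\Sigma$ joining two ends. It gives paths $\ell_t$ in $L_t$. Put
\[
I(t)=\int_{\ell_t}\lambda-\big[ru_r-2u\big]_{\p\ell_t}.
\]
This does not change when the endpoints move within the ends. If we keep them over fixed points of $\cC$, then $\frac d{dt}\int_{\ell_t}\lambda=[ru_{rt}-2\theta]_{\p\ell_t}$, so $I$ is constant. If we keep them at $r\approx\e$, then $I\to0$ by \eqref{start}. Thus $I=0$. Divide by $\e^2$, let $t\to0$, and compare with \eqref{G}. This proves Claim 1.

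\smallskip
We next regularize the scale. By Valiron's theorem on proximate orders \cite[Ch.~I, \S12]{L}, there are a $C^1$ function $\hat\e>0$ and a sequence $t_j\to0$ such that
\[
\e\lesssim\hat\e,\qquad \hat\e(t_j)\lesssim\e(t_j),\qquad \frac{d\log\hat\e}{d\log\tau}\to N\quad\text{as }t\to0 .
\]

Let $D=4N+1$, and let $2+c_0$ be the least element of $\cD$ greater than $2$. Given a heat polynomial $P$ with degrees in $(2,D]$, define a finite sum of monomials $U=U[P]$ by
\[
U=P+\cG Q^\natural(U).
\]
Here $Q^\natural(U)$ is the sum of those products in the Taylor series of $Q(U)$ whose type satisfies $e\geq0$ and $2i+e\leq D$. The degree of a product exceeds that of each factor by at least $c_0$, so this defines $U$ by induction on the degree. For the same reason, if $P'$ has degrees at least $\mu$, then $U[P+P']-U[P]-P'$ has degrees at least $\mu+c_0$. The types occurring in $U$ lie in a finite set independent of $P$, and they satisfy $e\geq0$ and $2i+e>2$.

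Write $U=\sum U_{i,e}$ according to type. For each type with $e<2$ and $dU_{i,e}\neq0$, let $l$ be the highest power of $\log r$ in $dU_{i,e}$. Put
\[
h_{i,e}=\big(\tau^i|\log\tau|^l\big)^{1/(2-e)},\qquad h=\hat\e+\sum h_{i,e}.
\]
Then $|h'|\lesssim h/\tau$ and $h=\tau^{\nu+o(1)}$, where $\nu$ lies in a finite subset of $(1/2,N]$ independent of $P$.

On $\{r\geq h\}$ we have $|\log r|\lesssim|\log s|\lesssim|\log\tau|$. It follows that $r^{-1}dU_{i,e}=O_*((h/r)^{2-e})$ for every type. For $e\geq2$ this uses $\tau^ih^{e-2}|\log\tau|^C\to0$, and for these types we also have the bound $O_*(s^c)$. Therefore
\begin{equation}\label{Usmall}
r^{-1}dU=O_*\big((h/r)^c+s^c\big).
\end{equation}
A discarded product with $e<0$ is $O_*((h/r)^{2-e})$. One with $e\geq0$ and degree greater than $D$ is $O_*(r^{-2}s^D)$. A Taylor remainder of high enough order is controlled by \eqref{Usmall}. So there is $\beta_0\in(0,\frac{n-2}2)$, independent of $P$, such that
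\begin{equation}\label{f}
f:=\Theta[U]-U_t=O_*\Big(r^{-2}\big(h^2(h/r)^{\beta_0}+s^D\big)\Big)
\end{equation}
wherever $r/h$ is large.

For $\mu_1\leq\mu\leq D$, say that $P$ has \emph{accuracy $\mu$} if $v=u-U[P]$ satisfies $|v|\leq C_\kappa s^\mu$ on $\{r\geq\kappa s\}$, near $s=0$, for every $\kappa>0$. By \eqref{start}, $P=0$ has accuracy $\mu_1$.

\smallskip
{\bf Claim 2.} If $P$ has accuracy $\mu$ and $0<\beta\leq\beta_0$, then for some $R_1$
\begin{equation}\label{inner}
|v|\lesssim h^2(h/r)^\beta+s^\mu(s/r)^\beta\qquad\text{on }\{r\geq R_1h\}.
\end{equation}

The function $v$ solves a linear equation $v_t=a^{ij}\nabla_{ij}v+b^i\nabla_iv+f$. By (b) and \eqref{Usmall}, $|a^{ij}-g^{ij}|+r|b|$ is as small as we wish when $R_1$ is large and $s$ is small. On $\{R_1h\leq r\leq\kappa\sqrt\tau\}$ consider
\[
B=K\big(h^{2+\beta}+\tau^{(\mu+\beta)/2}\big)r^{-\beta}.
\]
Since $|B_t|\lesssim B/\tau$, for small $\kappa$ and large $K$ we get from \eqref{f}
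\[
B_t-a^{ij}\nabla_{ij}B-b^i\nabla_iB\geq cr^{-2}B>|f|.
\]
For large $K$ we also have $B>|v|$ at an initial time and on $r=\kappa\sqrt\tau$. On $r=R_1h$ we have $|v_r|\lesssim h$, so $\p_r(\pm v-B)>0$ for large $K$. Thus $\pm v-B$ cannot first reach zero on the inner boundary. The maximum principle gives $|v|\leq B$, which proves Claim 2.

\smallskip
{\bf Claim 3.} There is $c_1>0$, independent of $P$ and $\mu$, with the following property. If $P$ has accuracy $\mu\leq4\nu$, then some $P+P'$ has accuracy $\mu+c_1$.
\smallskip

Take $\beta=\beta_0$. Since $2\nu(2+\beta)-\beta\geq\mu+\beta(2\nu-1)$, \eqref{inner} and \eqref{f} give
\[
|v|\lesssim s^\mu(s/r)^\beta,\qquad r^2f=O_*\big(s^{\mu+c}(s/r)^\beta\big).
\]
Choose $a>0$ with $a(2+\beta)<\mu_1-2$, and with $1+a<2\nu$ for all possible $\nu$. On $\{r\geq s^{1+a}\}$, interior estimates give $v=O_*(s^\mu(s/r)^\beta)$. Both $r^{-2}v$ and $r^{-1}dU$ are $O_*(s^c)$ there. Hence
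\[
(\p_t-\Delta)v=Q(u)-Q(U)+f=O\big(r^{-2}s^{\mu+c}(s/r)^\beta\big).
\]
Cut $v$ off between $r=s^{1+a}$ and $r=2s^{1+a}$. This adds an error $O(r^{-2}s^{\mu+a\beta}(s/r)^{2\beta})$.

Apply Lemma \ref{solve} to the resulting right side, with $2\beta$ in place of $\beta$. Then apply Lemma \ref{taylor} to the difference of the two solutions. For some $\mu'\in(\mu+c/2,\mu+c)\setminus\cD$, we obtain a heat polynomial $P'$ with
\[
|v-P'|\lesssim s^{\mu'}(s/r)^{2\beta}\qquad\text{on }\{r\geq2s^{1+a}\}.
\]
Its degrees lie in $[\mu,\mu')$, because $P$ has accuracy $\mu$. We may take $c<\min\{c_0,1\}$, and then $P+P'$ has accuracy $\mu'$. All the exponents $c$ are independent of $P$ and $\mu$, so Claim 3 follows.

\smallskip
After finitely many applications of Claim 3 we reach a $P$ with accuracy $\mu>4\nu$. Choose $\beta$ so small that $\mu+\beta>2\nu(2+\beta)$. By Claim 2,
\begin{equation}\label{match}
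h^{-2}\big|(u-U)(h\,\cdot,t)\big|\leq Cr^{-\beta}+o(1)
\end{equation}
locally uniformly on $\{r\geq R_1\}$ as $t\to0$.

From now on $t=t_j$, and we pass to subsequences freely. Under the rescaling in \eqref{match}, the terms of $U$ with $e\geq2$ tend to zero. The differential of a term with $e<2$ converges to $r^e$ times a dilation invariant one-form, since $\log(hr)/\log h\to1$. This limit is nonzero exactly when $h_{i,e}/h$ has a positive limit. For each $e$, that happens for at most one $i$.

Suppose that $h/\e\to\infty$. Then $\hat\e/h\to0$, so the rescaled $dU$ has a nonzero limit, which is a sum of homogeneous forms of degrees $e\geq0$. The rescaled $du$ tends to zero by (b). By \eqref{match}, the limit of the rescaled $dU$ then has a primitive which is $O(r^{-\beta})$. This is impossible. Hence $h\approx\e=\tau^{N+o(1)}$ along $t_j$. Combining \eqref{match} with Claim 1, we get
\begin{equation}\label{final}
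\e^{-2}U(\e\,\cdot,t_j)-c(t_j)=\phi+O(r^{-\beta})+o(1).
\end{equation}

If $0<e<2$, then $U_{i,e}$ and $dU_{i,e}$ have the same highest power of $\log r$. So the rescaled $U_{i,e}$ converges to $r^e$ times a smooth function on $S$. The limit vanishes unless $h_{i,e}\approx\e$, and this forces $e=2-i/N$.

The terms with $e=0$ have the form $\tau^i(\log r)^l\psi_{i,l}$. Split each $\psi_{i,l}$ into its mean over all of $S$ and a part with mean zero. The means give a function of $r$. Its rescaled differential converges to $k\,dr/r$, and $k=0$ unless $2N$ is an integer. By \eqref{final}, the sum of the rescaled parts with mean zero is bounded at fixed $r$. Their coefficients $\e^{-2}\tau^i(\log\e r)^l$ have pairwise different orders of magnitude. So this sum converges to a smooth function on $S$, which vanishes unless $2N$ is an integer.

Passing to the limit in \eqref{final} gives \eqref{res} with a remainder $O(r^{-\beta})$. The remainder is also $O_*(r^2)$, so by interpolation it is $O_*(r^{-\beta/2})$. Thus $\Sigma$ is $N$-resonant.
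\end{proof}

\begin{rem}
Condition (iii) does not depend on the choice of $\Phi$. Hence neither does resonance.
\end{rem}

\section{Proofs of Theorem \ref{yes} and Theorem \ref{no}}

\begin{proof}[Proof of Theorem \ref{yes}]
(i) On a planar end take $\Phi$ to be the standard identification. Then $\Theta$ is the right side of \eqref{PMA}, and $\Delta\phi=O(|D^2\phi|^3)$. Suppose that $D^2\phi=O_*(r^{-\eta})$. Solving Poisson's equation outside a ball shows that $\phi$ is an affine function plus $O_*(r^m)$, for every $m>\max\{2-3\eta,2-n\}$. After finitely many repetitions, $\phi$ is affine up to $O_*(r^{-\delta})$. For an integer $N$ this is \eqref{res}, with only the terms $j=N$ and $j=2N$.

(ii) Here $\phi=\psi+O_*(r^{-\delta})$ with $\psi$ locally constant. The primitive $G|_\Sigma$ of $\lambda$ is harmonic, because $\Sigma$ is minimal, and it tends to $-2\psi$ at infinity. If $\psi$ were constant, then $\lambda|_\Sigma=0$. In that case $\Sigma$ would be a smooth cone, hence a plane. So $\psi$ is not constant, and \eqref{res} holds exactly when $2N\in\Z$.

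For such $N$, consider the flow constructed in \S3, and put $m=2N-1\geq1$. Now $U=\tau^{2N}\psi$, and $U+V$ is $\psi$ times a polynomial in $\tau$ and $r^2$ of degree $4N$. The angle equals the time derivative of the potential. All other parts of the potential have time derivative $O(s^{\mu-2})$ on $\{r\geq\kappa s\}$. Therefore $|\theta|\leq C_\kappa s^{2m}$ on that set, for every $\kappa>0$.

Along the flow, $(\p_t-\Delta)\theta=0$ and $(\p_t-\Delta)|F|^2=-2n$. So
\[
B=2\tau^m-m\tau^{m-1}|F|^2
\]
is a supersolution, and $\tau^m\leq B\leq2\tau^m$ on $\{m|F|^2\leq\tau\}$. By the maximum principle, $|\theta|\lesssim s^{2m}$ everywhere. The interior gradient estimate at the scale $\rho$ now gives
\[
|H|=|\nabla\theta|\lesssim s^{4N-2}/\rho\lesssim s^{2N-2}\lesssim1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{no}]
We use the deformation theory of asymptotically conical special Lagrangians \cite{M,J1} in the following form.

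\smallskip
{\bf Claim.} Let $\Sigma$ be exact and asymptotically conical, with potential $\phi$. Let $f$ be a homogeneous harmonic function on $\cC$ of degree $\gamma\in[1,2)$. For small $a$ there are exact asymptotically conical special Lagrangians, diffeomorphic to $\Sigma$, with potentials $\phi+af+f_a+o(r^\gamma)$. Here $f_a$ is homogeneous of degree $\gamma$ and of size $O(a^2)$.
\smallskip

Take $m$ slightly larger than $\gamma$, with $(\gamma,m]\cap\Gamma=\emptyset$ and $2m-2<\gamma$. Let $C^{2,\alpha}_m$ be the weighted H\"older space of functions of growth $r^m$. By \cite{LM,M}, the operator $\Delta_\Sigma:C^{2,\alpha}_m\to C^{0,\alpha}_{m-2}$ is onto, and its kernel contains a function $\tilde f=f+o(r^\gamma)$. Moreover, a function in $C^{2,\alpha}_m$ whose Laplacian lies in $C^{0,\alpha}_{2m-4}$ equals a homogeneous harmonic function of degree $\gamma$, with a corresponding bound, plus $o(r^\gamma)$. The implicit function theorem gives $W=a\tilde f+O(a^2)$ in $C^{2,\alpha}_m$ such that the graph of $dW$ over $\Sigma$ is special Lagrangian. Then $\Delta_\Sigma W=O(a^2)$ in $C^{0,\alpha}_{2m-4}$. By \eqref{G} the graph is exact, with potential $\phi+W$. This proves the Claim.

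\smallskip
Let $S_0\cong\T^{n-1}$ be the link of the Harvey--Lawson cone \cite{HL}, on which $|z_1|=\dots=|z_n|$ and $\arg(z_1\cdots z_n)$ is constant. Choose the constant so that the cone has angle $0$. The neck
\[
\Sigma_0=\{\zeta\xi:\ \xi\in S_0,\ \zeta\in\C,\ \operatorname{Im}\zeta^n=1,\ 0<\arg\zeta<\pi/n\}
\]
is special Lagrangian, see \cite{H}. It is exact, it has bounded potential, and its two ends are asymptotic to Harvey--Lawson cones.

The function $\operatorname{Re}(z_1z_2)$ is an eigenfunction on $S_0$ with eigenvalue $2n-4$. So $\Gamma$ contains the positive root $\gamma$ of
\[
\gamma(\gamma+n-2)=2n-4 .
\]
For $n\geq4$ this is an algebraic integer in $(1,2)$, and so it is irrational.

By the Claim, deform $\Sigma_0$ to $\Sigma_1$, whose potential has a nonzero leading term of degree $\gamma$. Let $f$ be a nonzero linear function on one end of the cone and $0$ on the other. Use the Claim again, with this $f$ and a small $a\neq0$, to deform $\Sigma_1$ to $\Sigma_2$. No nonzero linear function on $\C^n$ vanishes on $S_0$. Hence, for small $a$, the function $af+f_a$ is not the restriction of a single linear function to both ends.

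Suppose that a translate of $\Sigma_1$ is $N_1$-resonant and a translate of $\Sigma_2$ is $N_2$-resonant. Translation by $z_0$ has velocity potential $\omega(\cdot,z_0)$, so it changes a potential by this linear function plus $o(r)$. Both translated potentials therefore still have a leading term of degree $\gamma$. Thus $N_1(2-\gamma)$ and $N_2(2-\gamma)$ are integers, and $N_1,N_2$ are irrational. So neither expansion \eqref{res} contains a term of degree $1$.

However, the difference of the two potentials is $af+f_a$, plus a linear function on $\C^n$, plus $o(r)$. Its part of degree $1$ is not zero, which is a contradiction. Hence one of $\Sigma_1,\Sigma_2$ has no resonant translate. Resonance is invariant under dilations, so Theorem \ref{main} completes the proof.
\end{proof}

\end{document}
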